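\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{\Large\bfseries Inference on Transitivity from a Single Network\\ with Degree Heterogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Network formation models with both degree heterogeneity and transitivity have lacked a distribution theory when only one network is observed. We provide one for dense exponential random graph models with a fixed effect for every node. The naive estimator, a logit regression of links on common neighbors and node dummies, can be inconsistent: on a uniformly random graph, its transitivity coefficient converges to $-16$. We remove the fixed effects through degree-preserving switches of links. The resulting tetrad estimator is asymptotically mixed normal, with a variance that can be estimated from the same network. For the model with covariates and triangles, the confidence intervals are valid uniformly over bounded parameter sets. These include phase transitions and the weakly identified region, where the rate falls from $n$ to $\sqrt n$ for $n$ nodes. Under weak dependence, we also prove that the exact conditional maximum likelihood estimator given the degrees is asymptotically normal, and that both estimators attain the optimal local rate.
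\end{abstract}

\section{Introduction}

In most social and economic networks, some agents have many more links than others, and two agents with common neighbors are more likely to be linked. Degree heterogeneity is usually modeled by a fixed effect for each node (Holland and Leinhardt 1981; Graham 2017). Transitivity is usually modeled by a triangle term in an exponential random graph model, or ERGM (Frank and Strauss 1986; Mele 2017). Heterogeneous degrees generate triangles on their own, so a credible estimate of transitivity requires both features in one model. Typically, the researcher observes only one network.

Inference in this setting faces three obstacles. First, the number of fixed effects grows with the network, which causes an incidental parameter problem (Neyman and Scott 1948). Second, all links are dependent, and the model has phase transitions, so sample averages need not have deterministic limits. Third, transitivity can be weakly identified. Over a wide range of parameters, a dense ERGM has the same graph limit as a model with independent links (Bhamidi, Bresler, and Sly 2011; Chatterjee and Diaconis 2013).

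In this paper, we develop a distribution theory that handles the three obstacles together. It covers undirected dense ERGMs with node effects, dyadic covariates, and finitely many subgraph counts. Besides the naive estimator, we study two estimators that condition on the degrees. One extends the tetrad logit of Graham (2017) to dependent links. The other maximizes the exact conditional likelihood.

We obtain three results. The naive fixed effects logit estimator is inconsistent even when the data are an Erd\H{o}s--R\'enyi graph (Theorem \ref{thm:naive}). The tetrad estimator yields valid confidence intervals without any weak dependence condition (Theorem \ref{thm:tetrad}). It needs only a rank condition, which we verify at all bounded parameter values in the model with covariates and triangles (Lemma \ref{lem:rank}). Under weak dependence, the conditional maximum likelihood estimator is asymptotically normal, and both estimators converge at the best possible local rate (Theorem \ref{thm:cmle}).

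The literature on networks with fixed effects mostly assumes conditionally independent links; see Chatterjee, Diaconis, and Sly (2011), Charbonneau (2017), Graham (2017), Jochmans (2018), and Dzemski (2019). Pelican and Graham (2020) condition on degrees to test the hypothesis of no strategic interaction, under which links are again independent. Snijders and van Duijn (2002) discuss conditional maximum likelihood estimation of ERGMs. Stewart and Schweinberger (2020) derive convergence rates for pseudo-likelihood estimators with node effects when known subpopulations limit the dependence. For ERGMs without node effects, Mukherjee and Xu (2023) analyze the two-star model, and Fang et al.\ (2024) prove central limit theorems for subgraph counts in the subcritical region. Mukherjee, Sen, and Wu (2026) study consistency of joint pseudo-likelihood estimation in cubic tensor models, which include the edge--triangle model. Closest to our method are Comets and Jan\v{z}ura (1998) and Deb (2025), who obtain self-normalized limits for conditionally centered sums without weak dependence. As far as we know, no earlier result gives confidence intervals for a triangle coefficient in a dense ERGM with unrestricted node effects.

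Section \ref{sec:model} defines the model and the estimators. Section \ref{sec:theory} states the results, Section \ref{sec:differences} compares them with earlier work, and Section \ref{sec:conclusion} lists what remains open. All proofs are in the Appendix.

\section{Model and estimators}\label{sec:model}

\subsection{Model}

There are $n$ nodes and a set $E$ of $N=n(n-1)/2$ dyads $e=ij$. We observe one network $A\in\{0,1\}^E$. Let $D$ be the $N\times n$ matrix of node dummies, so that $(D\alpha)_{ij}=\alpha_i+\alpha_j$ and $d=D'A$ is the degree sequence. Let $P$ be the orthogonal projection onto the columns of $D$, and let $M=I-P$. The model is
\begin{equation}\label{eq:model}
\Pr\nolimits_{\theta,\alpha}(A)\ \propto\ \exp\{\theta'T(A)+\alpha'd\},
\end{equation}
where $T(A)\in\mathbb R^p$ is a known vector of statistics, $\theta$ is the parameter of interest, and $\alpha\in\mathbb R^n$ collects the fixed effects. Covariates and fixed effects are treated as constants, so they may be related in any way.

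For a function $F$ of the network, $\partial_eF$ denotes its value at $A_e=1$ minus its value at $A_e=0$. The change statistics $Z_e=\partial_eT$ form the rows of an $N\times p$ matrix $Z$. With $\Lambda(x)=1/(1+e^{-x})$, model \eqref{eq:model} implies
\begin{equation}\label{eq:conditional}
\Pr(A_{ij}=1\mid\text{all other dyads})=\Lambda(\theta'Z_{ij}+\alpha_i+\alpha_j).
\end{equation}

\begin{example}[Homophily and transitivity]\label{ex:triangle}
Let $X$ be a matrix of dyadic covariates with rows $x_{ij}$, possibly with no columns. Let $\theta=(\beta,\gamma)$ and
\[
T(A)=\Big(X'A,\ \frac1n\sum_{i<j<k}A_{ij}A_{jk}A_{ik}\Big).
\]
Then $Z_{ij}=(x_{ij},z_{ij})$, where $z_{ij}=n^{-1}\sum_{k\ne i,j}A_{ik}A_{jk}$ is the share of common neighbors. The coefficient $\gamma$ measures transitivity.
\end{example}

\begin{example}[Other subgraphs]\label{ex:general}
A component of $T$ may be $n^{2-v}$ times the number of copies of a fixed graph on $v$ nodes. The copies may carry bounded weights that depend on covariates.
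\end{example}

\subsection{Estimation}

The \emph{naive estimator} treats \eqref{eq:conditional} as a logit model for independent observations and estimates $\theta$ and $\alpha$ jointly. It is the pseudo-likelihood estimator of Strauss and Ikeda (1990) with node dummies.

To remove $\alpha$, we use switches. A switch is an ordered tuple $t=(i,j,k,l)$ of distinct nodes, and we write $e\in t$ for its four dyads $ij$, $jk$, $kl$, $li$. Let $A_t$ be $A$ with these dyads set to $(1,0,1,0)$, and let $A^t$ be $A$ with them set to $(0,1,0,1)$. Define
\[
I_t=\mathbf 1\{A=A_t\},\qquad \nabla_tF=F(A^t)-F(A_t),\qquad \Delta_t=\nabla_tT .
\]
We call $t$ available if $I_t=1$. The networks $A_t$ and $A^t$ have the same degrees, so their probability ratio is $\exp(\theta'\Delta_t)$ whatever $\alpha$ is. The \emph{tetrad estimator} $\hat\theta$ minimizes the convex function
\[
L(\theta)=\frac1{n^2}\sum_tI_t\log\big(1+e^{\theta'\Delta_t}\big).
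\]
Its score, Hessian, and variance statistic are
\begin{gather*}
S(\theta)=-\frac1{n^2}\sum_tI_t\Lambda(\theta'\Delta_t)\Delta_t,\qquad
W(\theta)=\frac1{n^2}\sum_tI_t\dot\Lambda(\theta'\Delta_t)\Delta_t\Delta_t',\\
V(\theta)=\frac1{2n^2}\sum_tI_t\Lambda(\theta'\Delta_t)\,\Delta_t\,\big(\nabla_tS(\theta)\big)',
\end{gather*}
where $\dot\Lambda=\Lambda(1-\Lambda)$. The factor $\nabla_tS$ records how the entire score responds to one switch. This is how $V$ accounts for the dependence between links.

The \emph{conditional maximum likelihood estimator} $\check\theta$ maximizes $\Pr_\theta(A\mid d)$, which is also free of $\alpha$. Its information matrix is $\mathcal I(\theta)=\Var_\theta(T\mid d)$.

\begin{remark}[Computation]
In both examples, $L$, $S$, $W$, and $V$ can be evaluated in polynomial time. They require neither a normalizing constant nor simulation from the model. In contrast, $\check\theta$ requires expectations over all networks with the observed degrees.
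\end{remark}

\section{Asymptotic theory}\label{sec:theory}

We let $n\to\infty$ with $p$ fixed. The statistics, the true parameters $(\theta^0,\alpha^0)$, and the nonzero vector $\omega$ that defines a contrast $\omega'\theta$ may all change with $n$.

\subsection{Assumptions}

Let $v(e_1,\dots,e_k)$ be the number of nodes covered by the dyads $e_1,\dots,e_k$. We call a sequence of functions $F$ \emph{dense} if, for every $k\ge1$, there is a constant $C_k$ such that
\begin{equation}\label{eq:dense}
|\partial_{e_1}\cdots\partial_{e_k}F|\le C_k\,n^{2-v(e_1,\dots,e_k)}
\end{equation}
for all $n$, all networks, and all distinct dyads $e_1,\dots,e_k$.

\begin{assumption}[Model and rank conditions]\label{ass:model}~
\begin{enumerate}[i)]
\item Model: $A$ follows \eqref{eq:model}, and $|\theta^0|+\max_i|\alpha_i^0|$ is bounded.
\item Scaling: $T$ is dense.
\item Rank: $J=Z'MZ$ satisfies $n/\lambda_{\min}(J)=O_P(1)$.
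\end{enumerate}
\end{assumption}

\begin{remark}[Assumption \ref{ass:model}]
The bound in i) can be any constant. Both examples satisfy ii), because a graph on $v$ nodes has $O(n^{v-v(e_1,\dots,e_k)})$ copies through $k$ given dyads. A conventional rank condition would require $\lambda_{\min}(J)$ to be of order $n^2$. Part iii) asks only for order $n$, and so allows weak identification. It excludes functions of the degrees, such as the two-star count, about which the conditional likelihood has no information.
\end{remark}

\begin{lemma}[Rank condition for transitivity]\label{lem:rank}
In Example \ref{ex:triangle}, suppose that $X$ has bounded entries and $X'MX\succeq cNI$ for some $c>0$. Then Assumption \ref{ass:model} i) implies Assumption \ref{ass:model} iii).
\end{lemma}

Appendix \ref{app:rank} proves Lemma \ref{lem:rank}. The next assumption is used only in Theorem \ref{thm:cmle}.

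\begin{assumption}[Weak dependence]\label{ass:weak}
There are constants $C,c>0$ such that $\Var F\le C\,\E\sum_e(\partial_eF)^2$ for every function $F$, at every parameter value within distance $c$ of $(\theta^0,\alpha^0)$ in the maximum norm.
\end{assumption}

\begin{remark}[Assumption \ref{ass:weak}]
Let $c_{ef}$ be the largest change in the probability \eqref{eq:conditional} for dyad $e$ caused by changing dyad $f$. If $\max_e\sum_fc_{ef}\le r<1$, then $(1-r)\Var F\le\sum_e\E\Var(F\mid A_f,\,f\ne e)$ for all $F$ (Wu 2006). In Example \ref{ex:triangle}, $\sum_fc_{ef}\le|\gamma|/2$. Hence Assumption \ref{ass:weak} holds whenever $\sup_n|\gamma^0|<2$, for any $\beta^0$ and $\alpha^0$.
\end{remark}

\subsection{Asymptotic distribution}

We begin with the naive estimator, which fails in the simplest case of the model.

\begin{theorem}[Inconsistency of the naive estimator]\label{thm:naive}
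In Example \ref{ex:triangle} without covariates, let the links be independent with a fixed probability $q\in(0,1)$, so that $\gamma^0=0$. The naive estimator $\tilde\gamma$ exists with probability tending to one, and
\[
\tilde\gamma\overset{p}{\to}-\frac{2}{q(1-q)^2}.
\]
\end{theorem}

The proof is in Appendix \ref{app:naive}.

\begin{remark}[Theorem \ref{thm:naive}]
The linear part of $z_{ij}$ is $q(d_i+d_j-2A_{ij})/n$. The node dummies absorb the degrees and leave a small multiple of the outcome $A_{ij}$ in the regressor. This resembles the bias of Nickell (1981). Here the regressor has so little remaining variation that the bias does not vanish.
\end{remark}

For the tetrad estimator, write $\widehat W=W(\hat\theta)$ and $\widehat V=V(\hat\theta)$, and define
\[
\hat\sigma^2=\omega'\widehat W^{-1}\widehat V\widehat W^{-1}\omega,\qquad
\hat\sigma_0^2=\omega'\widehat W^{-1}\omega .
\]

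\begin{theorem}[Asymptotic distribution of the tetrad estimator]\label{thm:tetrad}
Under Assumption \ref{ass:model}, $\hat\theta$ exists with probability tending to one, and $\hat\theta-\theta^0=O_P(n^{-1/2})$. Every subsequence has a further subsequence along which
\[
\Big(\frac{\omega'(\hat\theta-\theta^0)}{\hat\sigma_0},\ \frac{\hat\sigma^2}{\hat\sigma_0^2}\Big)\overset{d}{\to}\big(\sqrt\tau\,\xi,\ \tau\big),
\]
where $\tau\ge0$ is a random variable and $\xi\sim\N(0,1)$ is independent of $\tau$. In particular, for all fixed $x,\varrho>0$,
\begin{equation}\label{eq:coverage}
\liminf_{n\to\infty}\Pr\Big(|\omega'(\hat\theta-\theta^0)|\le x\sqrt{\max(\hat\sigma^2,\varrho\hat\sigma_0^2)}\Big)\ge\Pr(|\xi|\le x).
\end{equation}
\end{theorem}

The proof is in Appendix \ref{app:tetrad}.

\begin{remark}[Theorem \ref{thm:tetrad}]
The theorem holds along arbitrary bounded parameter sequences. Under the conditions of Lemma \ref{lem:rank}, \eqref{eq:coverage} is therefore uniform over every bounded set of $(\beta,\gamma,\alpha)$, with $\alpha$ measured in the maximum norm. The floor $\varrho$ can be arbitrarily small. It guards against $\tau=0$, which we do not rule out under strong dependence.
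\end{remark}

\subsection{Conditional maximum likelihood and optimality}

Let $\bar J=(\E Z)'M(\E Z)+nI$ and $\bar\sigma^2=\omega'\bar J^{-1}\omega$.

\begin{theorem}[Normal limits and optimal rate]\label{thm:cmle}
Under Assumptions \ref{ass:model} and \ref{ass:weak}, the following statements hold.
\begin{enumerate}[i)]
\item $\hat\sigma^2>0$ with probability tending to one, and $\omega'(\hat\theta-\theta^0)/\hat\sigma\overset{d}{\to}\N(0,1)$.
\item $\check\theta$ exists with probability tending to one, and
\[
\frac{\omega'(\check\theta-\theta^0)}{\sqrt{\omega'\mathcal I(\check\theta)^{-1}\omega}}\overset{d}{\to}\N(0,1).
\]
\item Both estimators of $\omega'\theta^0$ have error $O_P(\bar\sigma)$. Conversely, there is a constant $C$ with the following property. For every $\delta\in(0,1]$ and all large $n$, some $(\theta^1,\alpha^1)$ within $O(n^{-1/2})$ of $(\theta^0,\alpha^0)$ in the maximum norm has $\omega'(\theta^1-\theta^0)=\delta\bar\sigma$, and the two distributions of $A$ are within $C\delta$ in total variation.
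\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{app:cmle}.

\begin{remark}[Rates]
By iii) with a small $\delta$, no estimator has error $o_P(\bar\sigma)$ at both parameter values. Consider Example \ref{ex:triangle} without covariates and with $\gamma^0=0$. If all node effects are equal, then $\E z$ is constant and $\bar\sigma=n^{-1/2}$. If they take two distinct fixed values on groups of equal size, then $\norm{M\E z}^2$ is of order $n^2$ and $\bar\sigma$ is of order $n^{-1}$. The standard errors adapt to these cases and to all intermediate ones.
\end{remark}

\begin{remark}[Efficiency]
The degrees are complete and sufficient for $\alpha$. The conditional score is therefore optimal among estimating functions that are unbiased for all $\alpha$, with sandwich variance $(\E\,\mathcal I(\theta^0))^{-1}$ (Godambe 1976). The proof of ii) shows that $\check\theta$ attains this variance.
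\end{remark}

\section{Differences to earlier results}\label{sec:differences}

\subsection{Models with conditionally independent links}

When $T=X'A$, our objective is that of the tetrad logit of Graham (2017). Two switches without a common dyad then contribute independent terms to the score. With transitivity, such terms are dependent, and a switch also changes the regressors of other switches. A variance formula based only on shared dyads misses both effects. The statistic $V$ includes them, and it satisfies $\E V(\theta^0)=\Var S(\theta^0)$ exactly.

The incidental parameter problem is also more severe. With exogenous covariates in a dense network, the joint estimator has a bias of the same order as its standard deviation (Graham 2017; Dzemski 2019). In Theorem \ref{thm:naive}, the bias is of order one, although an error of order $n^{-1/2}$ is attainable.

\subsection{Models with dependent links}

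Our score is the generator of a reversible Markov chain applied to $T$, up to sign. It is thus a time-invariance estimating function in the sense of Baddeley (2000). We analyze it with exchangeable pairs (Stein 1986) and a random normalization, as Comets and Jan\v{z}ura (1998) and Deb (2025) normalize conditionally centered sums. The new difficulty is weak identification. The useful variation in $Z$ can consist entirely of sampling noise, and the leading term of the score is then cubic in the links. We do not linearize the score. Instead, we show that one switch changes the normalized $J$, $W$, and $V$ much less than it changes the normalized score. This follows the principle behind second-order Poincar\'e inequalities (Chatterjee 2009).

Theorem \ref{thm:cmle} ii) requires a central limit theorem for $T$ given all $n$ degrees. Sah and Sawhney (2023) prove such a theorem for subgraph counts in uniformly random dense regular graphs. Lemma \ref{lem:clt} gives one for dependent links and for the typical degree sequences of \eqref{eq:model}. Its proof needs no enumeration of graphs with given degrees.

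\section{Conclusion}\label{sec:conclusion}

One dense network suffices for valid inference on transitivity when every node has its own effect. Adding node dummies to a logit regression does not achieve this, but conditioning on degrees does.

Our results are asymptotic and require bounded node effects, so they do not cover sparse networks. We have also not determined the limit of the conditional maximum likelihood estimator under strong dependence. These questions, the extension to directed networks, and a study of finite-sample accuracy remain open.

\clearpage
{\noindent\LARGE\textbf{Appendix}}
\appendix

\section{Notation}

The positive constants $c$ and $C$ do not depend on $n$ or on the network, and $n$ is taken large. We write $|\cdot|$ for the Euclidean or Frobenius norm in fixed dimension, and $\norm{\cdot}$ when the dimension grows. The matrix $\partial F$ has rows $\partial_eF$. Functions of $\theta$ are evaluated at $\theta^0$ unless stated otherwise.

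Since $D'D=(n-2)I+\mathbf{11}'$, the matrices $n(D'D)^{-1}$, $P$, and $M$ are bounded as operators in the maximum norm, and $\norm{Pg}^2\le\norm{D'g}^2/(n-2)$.

\medskip\noindent\textbf{Switch chain.} Define
\[
r_t=n^{-2}I_t\Lambda(\theta^{0\prime}\Delta_t),\qquad
\G F=\sum_tr_t\nabla_tF,\qquad
\Gamma(F,G)=\frac12\sum_tr_t\nabla_tF\,(\nabla_tG)',
\]
and let $\Dir(F)=\E\,\Gamma(F,F)$ for scalar $F$. Then $S=-\G T$ and $V=\Gamma(T,S)$. As $\Delta_t$ is bounded, $cn^{-2}\le r_t\le n^{-2}$ for available $t$.

The switch $t^*=(j,k,l,i)$ reverses $t=(i,j,k,l)$, and $\Pr(A)r_t(A)=\Pr(A^t)r_{t^*}(A^t)$ for available $t$. The map $(A,t)\mapsto(A^t,t^*)$ is a bijection on such pairs and preserves degrees. Averaging over it gives
\begin{equation}\label{eq:parts}
\E[(\G F)G'\mid d]=-\E[\Gamma(F,G)\mid d].
\end{equation}
In particular, $\E[\G F\mid d]=0$.

\medskip\noindent\textbf{Counting.} Let $b$ be the $N\times N$ matrix with entries $b_{ef}=n^{2-v(e,f)}$ and columns $b_f$. Its entries are $1$, $n^{-1}$, and $n^{-2}$ for equal, adjacent, and disjoint dyads. It is symmetric with row sums at most $4$, so it is bounded in the Euclidean and maximum norms. Counting shared nodes gives
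\[
(b^2)_{ef}\le Cb_{ef},\qquad \sum_hn^{2-v(e,f,h)}\le Cb_{ef},\qquad \#\{t:e,f\in t\}\le Cn^2b_{ef}.
\]
For a nonnegative vector $a\in\mathbb R^E$, put $a[t]=\sum_{e\in t}a_e$. These bounds imply, for nonnegative $a$ and $\tilde a$,
\begin{equation}\label{eq:count}
\frac1{n^2}\sum_ta[t]\,\tilde a[t]\le C\norm a\norm{\tilde a},\qquad
\frac1{n^2}\sum_ta[t]\,b_f[t]\le C(ba)_f .
\end{equation}
Finally, let $g\{t\}=g_{jk}+g_{li}-g_{ij}-g_{kl}$. This signed sum vanishes on the columns of $D$, so $g\{t\}=(Mg)\{t\}$.

\section{Proofs of the main results}

The proofs use Lemmas \ref{lem:dense}--\ref{lem:clt} of Appendix \ref{app:intermediate}. None of these lemmas relies on Assumption \ref{ass:model} iii).

\subsection{Proof of Lemma \ref{lem:rank}}\label{app:rank}

Let $M_1$ project off the columns of $X$ and $D$, and let $F=\norm{M_1z}^2\le N$. The vector $h=(X'MX)^{-1}X'Mz$ is bounded, and
\[
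\norm{M(X\beta+\gamma z)}^2=\norm{MX(\beta+\gamma h)}^2+\gamma^2F .
\]
Hence $\lambda_{\min}(J)\ge cF$, and it suffices to show that $n/F=O_P(1)$. For available $t$, we have $\nabla_tF=2(M_1z)'\nabla_tz+\norm{M_1\nabla_tz}^2$. Therefore
\[
\G F=2(M_1z)'\G z+G,\qquad G=\sum_tr_t\norm{M_1\nabla_tz}^2\ge0 .
\]

We claim that $G\ge cn$ on the event $\Omega$ of Lemma \ref{lem:abundant}. By part i) of that lemma, at least $cn^4$ switches are available. Fix one, $t=(i,j,k,l)$. For every other node $m$,
\[
\nabla_tz_{im}=-\nabla_tz_{km}=(A_{lm}-A_{jm})/n .
\]
Choose $m_0=\lfloor cn\rfloor$ such nodes with $A_{lm}-A_{jm}=1$, and $m_0$ with $A_{lm}-A_{jm}=-1$. Set $g_{im}=-g_{km}=A_{lm}-A_{jm}$ for the chosen nodes, and $g_e=0$ elsewhere. Then $D'g=0$, $\norm g^2=4m_0$, and $g'\nabla_tz=4m_0/n$. Thus $\norm{M\nabla_tz}^2\ge c/n$. Since $\norm{\nabla_tz}_1\le C$ and $MX$ has bounded entries, projecting off $MX$ lowers this by at most $C/n^2$. The claim follows.

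Fix $\delta\in(0,1/4)$ and a smooth function $\varphi$ whose derivative $\dot\varphi$ lies in $[0,1]$, equals $1$ on $[0,\delta]$, and vanishes beyond $2\delta$. Since $\norm{\nabla_tz}^2\le C/n$, the difference $\nabla_t\varphi(F/n)$ vanishes for all available $t$ unless $F\le n$. Also $|\nabla_tF|\le C(ba)[t]+C/n$, where $a_e=|(M_1z)_e|$. By \eqref{eq:count}, $\sum_tr_t(\nabla_tF)^2\le C(F+1)$. Taylor's formula now gives
\[
0=\E\,\G\varphi(F/n)=\frac1n\,\E\big[\dot\varphi(F/n)\{2(M_1z)'\G z+G\}\big]+o(1).
\]
Lemma \ref{lem:dense} gives $\E\norm{\G z}^2\le Cn$, and $\norm{M_1z}\le\sqrt{2\delta n}$ wherever $\dot\varphi(F/n)\ne0$. It follows that $\limsup_n\Pr(F\le\delta n)\le C\sqrt\delta$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:naive}}\label{app:naive}

Let $u_e=A_e-q$, $s=q(1-q)$, and $y_{ij}=n^{-1}\sum_{k\ne i,j}u_{ik}u_{jk}$. Expanding the product in $z_{ij}$ shows that $z$ and $w=y-2qu/n$ differ by a vector in the column space of $D$. Put $\tilde w=Mw=Mz$.

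Distinct products of the $u_e$ over sets of dyads are uncorrelated. Hence $y'u=O_P(\sqrt n)$, $\norm{Pu}^2=O_P(n)$, and $\norm{D'w}^2=O_P(n)$, so that $\norm{Pw}=O_P(1)$. Further,
\[
\norm y^2=\frac1{n^2}\sum_{i<j}\sum_ku_{ik}^2u_{jk}^2+\frac1{n^2}\sum_{i<j}\sum_{k\ne l}u_{ik}u_{jk}u_{il}u_{jl}=\frac{s^2n}2+o_P(n),
\]
and $\norm u^2=sn^2/2+o_P(n^2)$. We obtain
\begin{equation}\label{eq:naive}
\tilde w'u=-qsn+o_P(n),\qquad \norm{\tilde w}^2=s^2n/2+o_P(n).
\end{equation}

Let $\Pi=P+\tilde w\tilde w'/\norm{\tilde w}^2$ and $\epsilon=\sqrt{\log n/n}$. By Hoeffding's inequality and \eqref{eq:naive}, with probability tending to one, $\norm{\tilde w}_\infty$ and $\norm{\Pi u}_\infty$ are at most $C\epsilon$. On this event, $\Pi$ has norm at most $C\sqrt{\log n}$ as an operator in the maximum norm, because $\norm{\tilde w}_1\le n\norm{\tilde w}$.

Let $\eta$ be the fitted index minus the true index. The likelihood equations read $\eta=s^{-1}\Pi(u-\rho(\eta))$, where
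\[
\rho_e(\eta)=\Lambda(\Lambda^{-1}(q)+\eta_e)-q-s\eta_e,\qquad |\rho_e(\eta)|\le\eta_e^2 .
\]
For a large constant $C'$, the right-hand side maps $\{\norm\eta_\infty\le C'\epsilon\}$ into itself. By Brouwer's theorem there is a solution in this set. By strict concavity it is the unique maximizer. Finally, $\tilde\gamma=\tilde w'(u-\rho(\eta))/(s\norm{\tilde w}^2)$ and $|\tilde w'\rho(\eta)|\le Cn\norm{\tilde w}\epsilon^2=o_P(n)$. So \eqref{eq:naive} gives $\tilde\gamma\overset{p}{\to}-2q/s^2$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:tetrad}}\label{app:tetrad}

\noindent\textbf{Normalization.} Let $R=R(A)$ be the upper triangular matrix with positive diagonal such that $R'(J+nI)R=I$. Then $|R|\le Cn^{-1/2}$. Define
\[
U=R'S,\qquad H=R'WR,\qquad \Psi=R'VR,\qquad \bar\omega=R'\omega/|R'\omega|,\qquad Y=(H,\Psi,\bar\omega).
\]
By Lemma \ref{lem:dense}, $S$ is dense. Apply Lemma \ref{lem:local} with this $R$, and write $a=a^T$ and $s=a^T+a^S$. Since $\norm{MZR}^2\le p$, we have $\norm a\le C$. Lemma \ref{lem:local} ii) and Lemma \ref{lem:dense} give $\E\norm{(\partial S)R}^2\le C+CN/n^2$. Together with \eqref{eq:count} and Lemma \ref{lem:local} i), this yields
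\begin{equation}\label{eq:sizes}
\norm a\le C,\quad \norm a_\infty\le Cn^{-1/2},\quad \E\norm s^2\le C,\quad |H|\le C,\quad |\Psi|\le C\norm s .
\end{equation}
Since $\Delta_t=Z\{t\}+O(1/n)$, Lemma \ref{lem:abundant} ii) gives $W\succeq cJ-CI$ on $\Omega$. With $\lambda=\lambda_{\min}(J)$, it follows that $\lambda_{\min}(H)\ge c\lambda/(\lambda+n)-C/n$. By Assumption \ref{ass:model} iii), $H^{-1}=O_P(1)$.

\medskip\noindent\textbf{Effect of one switch.} Let $t$ be available. Put
\[
\epsilon_t=n^{-1/2}(ba)[t],\qquad \epsilon_t^*=n^{-1/2}(bs)[t],
\]
so that $n^{-3/2}\le\epsilon_t\le C/n$ and $\epsilon_t\le\epsilon_t^*$. Row $e$ of $y=(\nabla_tZ)R$ has norm at most $Cn^{-1/2}\sum_{h\in t,\,h\ne e}b_{eh}$, so $\norm y^2\le C/n^2$. Hence
\[
R'(\nabla_tJ)R=(MZR)'y+y'(MZR)+y'My=O(\epsilon_t).
\]
The Cholesky factor is a smooth function of a matrix near $I$, and upper triangular matrices with positive diagonal form a group. Therefore $R(A^t)=R(I+E_t)$ with $|E_t|\le C\epsilon_t$. Lemma \ref{lem:local} iii) gives
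\begin{equation}\label{eq:frozen}
|R'(\nabla_tW(\theta))R|\le C\epsilon_t\ \text{ for bounded }\theta,\qquad |R'(\nabla_tV)R|\le C\epsilon_t^* .
\end{equation}
Combining these bounds with $|R'\nabla_tS|\le Cs[t]$, we get
\begin{equation}\label{eq:increments}
\nabla_tU=R'\nabla_tS+O\big(\epsilon_t|U|+\epsilon_ts[t]\big),\qquad
|\nabla_tY|\le C\big(\epsilon_t^*+\epsilon_t\norm s\big).
\end{equation}

\medskip\noindent\textbf{Stein identity.} Apply \eqref{eq:parts} with $F=T$ and $G=RU$. By \eqref{eq:count} and \eqref{eq:increments},
\[
\E|U|^2=\frac12\,\E\sum_tr_t(R'\Delta_t)'\big\{(I+E_t)U(A^t)-U\big\}\le C\,\E\big(\norm s+n^{-1/2}|U|\big).
\]
So $\E|U|^2\le C$. Now let $\varphi(u,y)$ be bounded with bounded first and second derivatives. Write $\varphi$ for $\varphi(U,Y)$ and $\varphi_u$ for its gradient in $u$. Applying \eqref{eq:parts} to the entries of $R\varphi$ gives
\[
\E[U\varphi]=\frac12\,\E\sum_tr_t\big\{R'\Delta_t\,\nabla_t\varphi+O(\epsilon_ta[t])\big\}.
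\]
By Taylor's formula and \eqref{eq:increments},
\[
\nabla_t\varphi=(R'\nabla_tS)'\varphi_u+O\big(s[t]^2+\epsilon_t^*+\epsilon_t(|U|+\norm s)\big).
\]
We multiply by $r_t|R'\Delta_t|\le Cn^{-2}a[t]$ and sum over $t$. By \eqref{eq:count} and \eqref{eq:sizes}, the error terms contribute at most $Cn^{-1/2}(1+\norm s^2+|U|)$. Thus
\begin{equation}\label{eq:stein}
\E[U\varphi]=\E[\Psi\varphi_u]+O(n^{-1/2}).
\end{equation}

The pair $(U,Y)$ has bounded second moments. Take a subsequence along which it converges in distribution, and denote the limit by the same letters. By uniform integrability, \eqref{eq:stein} holds for the limit without error. Choose $\varphi=e^{\mathrm i\zeta'u}\psi(y)$ with $\psi$ smooth and compactly supported. Then, almost surely,
\[
\E[Ue^{\mathrm i\zeta'U}\mid Y]=\mathrm i\Psi\zeta\,\E[e^{\mathrm i\zeta'U}\mid Y]
\]
for all rational $\zeta$, and by continuity for all $\zeta$. So $m(x)=\E[e^{\mathrm ix\zeta'U}\mid Y]$ solves $\dot m(x)=-x\,\zeta'\Psi\zeta\,m(x)$, and $m(x)=\exp(-x^2\zeta'\Psi\zeta/2)$. Since $|m|\le1$, we must have $\zeta'\Psi\zeta\ge0$. In the limit, therefore,
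\begin{equation}\label{eq:mixed}
U\mid Y\ \sim\ \N\big(0,(\Psi+\Psi')/2\big).
\end{equation}

\medskip\noindent\textbf{The estimator.} Since $n^{-2}\sum_ta[t]^3\le Cn^{-1/2}$,
\[
L(\theta^0+Rh)-L(\theta^0)=-h'U+\tfrac12h'Hh+O(n^{-1/2}|h|^3).
\]
As $L$ is convex and $H^{-1}=O_P(1)$, a unique minimizer $\hat\theta=\theta^0+R\hat h$ exists with probability tending to one, and $\hat h=H^{-1}U+o_P(1)$. In particular, $\hat\theta-\theta^0=O_P(n^{-1/2})$.

Replacing $\theta^0$ by $\hat\theta$ changes each weight $\Lambda$ or $\dot\Lambda$ by $O(n^{-1/2}|\hat h|)$. The derivative of $S$ in $\theta$ is $-W$, so by \eqref{eq:frozen} it changes $R'\nabla_tS$ by $O(\epsilon_t|\hat h|)$. By \eqref{eq:count}, $R'\widehat WR=H+o_P(1)$ and $R'\widehat VR=\Psi+o_P(1)$. The pair in the theorem thus equals
\[
\Big(\frac{\bar\omega'H^{-1}U}{(\bar\omega'H^{-1}\bar\omega)^{1/2}},\ \frac{\bar\omega'H^{-1}\Psi H^{-1}\bar\omega}{\bar\omega'H^{-1}\bar\omega}\Big)+o_P(1),
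\]
and \eqref{eq:mixed} gives its limit. The portmanteau theorem then gives \eqref{eq:coverage}.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm:cmle}}\label{app:cmle}

\noindent\textbf{Normalization.} Let $\bar Z=\E Z$. Assumption \ref{ass:weak} and \eqref{eq:dense} give $\E|Z_e-\bar Z_e|^2\le C/n$, so $\E\norm{Z-\bar Z}^2\le Cn$. Hence $J+nI$ and $\bar J$ bound each other up to factors that are $O_P(1)$. Also $\E J\succeq\bar Z'M\bar Z$, and $\E J\succeq cnI$ by Assumption \ref{ass:model} iii). So $\E J\succeq c\bar J$.

Let $\bar R=\bar J^{-1/2}$ and $\Theta=(D'D)^{-1}D'\bar Z$. The entries of $\Theta$ are bounded. For a unit vector $u$, put
\[
\kappa=\bar Ru,\qquad F=\kappa'(T-\Theta'd),\qquad F^\circ=F-\E[F\mid d].
\]
Then $|\kappa|\le n^{-1/2}$ and $\partial F=M\bar Z\kappa+(Z-\bar Z)\kappa$. So $F$ is regular in the sense of Appendix \ref{app:given}, and so is $\G F$. Thus $\E(F^\circ)^2$ and $\E(\G F)^2$ are bounded. Lemma \ref{lem:poincare} i) and $\E\norm{M\partial F}^2=\kappa'(\E J)\kappa\ge c$ give $\Dir(F)\ge c$. Since $\Dir(F)=-\E[F^\circ\G F]$, the Cauchy--Schwarz inequality yields
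\begin{equation}\label{eq:twosided}
c\le\E(F^\circ)^2\le C,\qquad c\le\E(\G F)^2\le C,
\end{equation}
uniformly in $u$.

\medskip\noindent\textbf{A path of distributions.} Fix $x_0>0$. For $x\in[0,x_0]$, let $\Pr_x$ have parameters $(\theta^0+x\kappa,\ \alpha^0-x\Theta\kappa)$. These are within $O(n^{-1/2})$ of the true values, and $\Pr_x(A)\propto e^{xF}\Pr_0(A)$. Let $\varsigma(x)^2=\Var_xF$ and $m(x)=\norm{(\E_xZ-\bar Z)\kappa}$. Assumption \ref{ass:weak} gives $\sum_e\Var_x(Z_e'\kappa)\le C$, and then
\[
\varsigma(x)^2\le C\,\E_x\norm{\partial F}^2\le C\big(1+m(x)^2\big).
\]
The derivative of $\E_x[Z_e'\kappa]$ in $x$ is the covariance of $Z_e'\kappa$ and $F$. Hence $m(x)\le C\int_0^x\varsigma$. By Gronwall's inequality, $\varsigma$ is bounded on $[0,x_0]$. Since $\varsigma^2$ is the second derivative of $\log\E e^{xF}$, it follows that
\begin{equation}\label{eq:path}
\E e^{x(F-\E F)}\le C,\qquad \mathrm{TV}(\Pr\nolimits_0,\Pr\nolimits_x)\le\frac12\int_0^x\varsigma\le Cx,
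\end{equation}
with $C$ depending on $x_0$.

\medskip\noindent\textbf{Part i).} By Lemma \ref{lem:clt} i) and \eqref{eq:parts}, $\kappa'V\kappa=\Gamma(F,-\G F)=\E(\G F)^2+o_P(1)$. By polarization and \eqref{eq:twosided}, $V+V'\succeq c\bar J$ with probability tending to one. So $\Psi+\Psi'$ is positive definite with an inverse that is $O_P(1)$. Every limit $\tau$ in Theorem \ref{thm:tetrad} is then positive almost surely, which proves i).

\medskip\noindent\textbf{Part ii).} Let $Q=\bar R(T-\E[T\mid d])$, so that $u'Q=F^\circ$. By \eqref{eq:twosided}, we may pass to a subsequence along which $\E QQ'$ converges to a positive definite matrix $\Sigma$. By Lemma \ref{lem:clt} ii), the conditional distribution of $Q$ given $d$ converges in probability to $\N(0,\Sigma)$.

By \eqref{eq:path} and $\E[F\mid d]-\E F=O_P(1)$, we have $\E[e^{h'Q}\mid d]=O_P(1)$ for each fixed $h$. By truncation, $K(h)=\log\E[e^{h'Q}\mid d]$ and its first two derivatives converge in probability to those of $h'\Sigma h/2$, uniformly on compact sets.

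The conditional log-likelihood ratio of $\theta^0+\bar Rh$ to $\theta^0$ is the concave function $h'Q-K(h)$. Its maximizer therefore exists with probability tending to one and equals $\check h=\Sigma^{-1}Q+o_P(1)$. Finally, $\bar R\,\mathcal I(\check\theta)\bar R$ is the Hessian of $K$ at $\check h$, which converges in probability to $\Sigma$. This proves ii).

\medskip\noindent\textbf{Part iii).} The two errors are $\omega'R\hat h$ and $\omega'\bar R\check h$. Both are $O_P(\bar\sigma)$, because $|R'\omega|^2=\omega'(J+nI)^{-1}\omega=O_P(\bar\sigma^2)$. For the converse, take $u=\bar R\omega/\bar\sigma$, so that $\omega'\kappa=\bar\sigma$, and apply \eqref{eq:path} with $x_0=1$ and $x=\delta$.\hfill\qedsymbol

\section{Intermediate results}\label{app:intermediate}

Assumption \ref{ass:model} i) and ii) are in force throughout this section.

\subsection{Switches of dense functions}

The difference $\nabla_tF$ does not depend on the dyads in $t$. It is a signed sum of the four differences $\partial_eF$, $e\in t$, evaluated at networks that agree with $A$ outside $t$. For dense $F$, it is therefore bounded, and
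\begin{equation}\label{eq:first}
|\partial_f\nabla_tF|\le Cb_f[t],\qquad |\partial_fI_t|\le\mathbf 1\{f\in t\}\le b_f[t],\qquad |\partial_fr_t|\le Cn^{-2}b_f[t].
\end{equation}

\begin{lemma}[The generator preserves density]\label{lem:dense}
If $F$ is dense, then $\G F$ is dense, and $\E|\G\partial_fF|^2\le C/n$ for every dyad $f$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:dense}.} For a set $B$ of dyads, let $\partial_B$ be the corresponding mixed difference. Let $o_t(B)$ be the number of nodes covered by $B$ that are not among the four nodes of $t$. By \eqref{eq:dense}, the vector $m=(I_t,\Delta_t,\nabla_tF)$ satisfies $|\partial_Bm|\le C_{|B|}n^{-o_t(B)}$ for all $B$, including the empty set.

Every fixed smooth function of $m$ satisfies the same type of bound. To see this, extend $m$ multilinearly in the coordinates in $B$, and write $\partial_B$ as the integral of a mixed partial derivative. The chain rule gives a sum over partitions $B=B_1\cup\dots\cup B_j$, and $\sum_io_t(B_i)\ge o_t(B)$.

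This applies to $I_t\Lambda(\theta^{0\prime}\Delta_t)\nabla_tF$, uniformly in bounded $\theta^0$. If $B$ covers $v$ nodes, then $O(n^{4-j})$ switches share exactly $j$ of them. Hence $|\partial_B\G F|\le Cn^{-2}\sum_jn^{4-j}n^{-(v-j)}\le Cn^{2-v}$.

For the second claim, let $G=\partial_fF$, and let $a$ be $b_f$ with its entry $f$ set to zero. Then $\norm a^2\le C/n$ and $|\nabla_tG|\le Ca[t]$. The difference $\partial_h\nabla_tG$ vanishes for $h=f$, and it is otherwise at most $C\sum_{e\in t}n^{2-v(e,f,h)}$. By the product rule, \eqref{eq:first}, and \eqref{eq:count},
\[
|\partial_h\G G|\le C(ba)_h+Ca_h\le C(ba)_h .
\]
Now \eqref{eq:parts} and \eqref{eq:count} give $\E|\G G|^2=-\E\tr\Gamma(G,\G G)\le C\norm a\norm{ba}\le C/n$.\hfill\qedsymbol

\begin{lemma}[Normalized bounds]\label{lem:local}
Let $F$ and $G$ be dense. Fix a network $A$ and a matrix $R$ with $|R|\le Cn^{-1/2}$, and put $a^F_e=|R'(M\partial F(A))_e|+1/n$. Then $\norm{a^F}_\infty\le Cn^{-1/2}$. For every $\tilde A$ that differs from $A$ in a bounded number of dyads:
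\begin{enumerate}[i)]
\item $\nabla_tF(\tilde A)=(\partial F(A))\{t\}+O(1/n)$ and $|R'\nabla_tF(\tilde A)|\le Ca^F[t]$;
\item $|R'\partial_f\G F(A)|\le C(ba^F)_f+Cn^{-1/2}|\G\partial_fF(A)|$;
\item $|R'\{\partial_f\Gamma(F,G)(\tilde A)\}R|\le Cn^{-1/2}\big(b(a^F+a^G)\big)_f$.
\end{enumerate}
Part iii) remains true if, in $r_t$, $\Lambda$ is replaced by $\dot\Lambda$ and $\theta^0$ by any bounded $\theta$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:local}.} The bound on $\norm{a^F}_\infty$ holds because $M$ is bounded in the maximum norm. Changing one dyad changes any $\partial_eF$ by $O(1/n)$. This gives the first claim in i), and $g\{t\}=(Mg)\{t\}$ gives the second.

For ii), the product rule writes $\partial_f\G F(A)$ as
\[
\sum_t(\partial_fr_t)\nabla_tF(\tilde A)+\sum_tr_t(A)\,\partial_f\nabla_tF,
\]
where $\tilde A$ is $A$ with dyad $f$ flipped. After multiplication by $R'$, the first sum is at most $C(ba^F)_f$ by i), \eqref{eq:first}, and \eqref{eq:count}. In the second sum, $\partial_f\nabla_tF=\nabla_t\partial_fF$ if $f\notin t$. If $f\in t$, the left side is zero and the right side is $O(1/n)$. Such switches have total rate at most $8$. So the second sum is $\G\partial_fF+O(1/n)$, and the error is absorbed because $(ba^F)_f\ge1/n$.

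For iii), apply the product rule to $(r_t\nabla_tF)(\nabla_tG)'$. Bound the differenced factor by \eqref{eq:first} and $|R|\le Cn^{-1/2}$, and the other factor by i). Each switch contributes at most $Cn^{-5/2}b_f[t]\,(a^F[t]+a^G[t])$. Now use \eqref{eq:count}. Only the smoothness of $\Lambda$ and the boundedness of $\theta^0$ were needed.\hfill\qedsymbol

\subsection{Available switches}

\begin{lemma}[Switches detect all non-additive variation]\label{lem:abundant}
There is an event $\Omega$ with $\Pr(\Omega^c)\le Ce^{-c\sqrt n}$ on which:
\begin{enumerate}[i)]
\item for all nodes $j\ne l$, at least $cn$ other nodes $m$ have $A_{jm}=1$ and $A_{lm}=0$;
\item $n^{-2}\sum_tI_t\,g\{t\}^2\ge c\norm{Mg}^2$ for all $g\in\mathbb R^E$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:abundant}.} Reveal the dyads in a fixed order, and let $\nu_e$ be the probability of $A_e=1$ given the earlier dyads. It is an average of the probabilities \eqref{eq:conditional}, so $c\le\nu_e\le1-c$. Let $Q_1$ and $Q_0$ be the symmetric $n\times n$ matrices with zero diagonal and entries $A_e/\nu_e$ and $(1-A_e)/(1-\nu_e)$. Each entry off the diagonal is bounded and has conditional mean one when it is revealed.

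If $x$ and $y$ are entries for two different dyads, with $x$ revealed first, then $xy-1=(x-1)+x(y-1)$ is a sum of two bounded martingale differences. Apply Azuma's inequality and a union bound. We obtain an event $\Omega$ of the stated probability on which, for $r,s\in\{0,1\}$, all row sums of $Q_r$ and all off-diagonal entries of $Q_rQ_s$ are $n+O(n^{3/4})$. The entries of $Q_1Q_0$ give i).

On $\Omega$, every entry of $Q_0Q_1Q_0$ and $Q_1Q_0Q_1$ is $n^2(1+o(1))$. The matrix $(Q_r-\mathbf{11}')^2$ has off-diagonal entries $O(n^{3/4})$ and diagonal entries $O(n)$. So $Q_r-\mathbf{11}'$ has spectral norm $o(n)$.

Neither side of ii) changes when we add a vector $D\alpha$ to $g$. By weighted least squares we may therefore assume that $\sum_j(Q_1)_{ij}g_{ij}=0$ for all $i$. Let $G_r$ and $K_r$ be the matrices with entries $(Q_r)_{ij}g_{ij}$ and $(Q_r)_{ij}g_{ij}^2$, so that $G_1\mathbf 1=0$. The weight $(Q_1)_{ij}(Q_0)_{jk}(Q_1)_{kl}(Q_0)_{li}$ is bounded, and it vanishes unless $(i,j,k,l)$ is an available switch. Summing $g\{t\}^2$ with these weights and expanding the square gives
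\begin{align*}
C\sum_tI_t\,g\{t\}^2\ \ge\ &2\tr(K_1Q_0Q_1Q_0)+2\tr(K_0Q_1Q_0Q_1)\\
&+2\tr(G_1Q_0G_1Q_0)+2\tr(G_0Q_1G_0Q_1)-8\tr(G_1G_0Q_1Q_0).
\end{align*}
The first line on the right is at least $(4-o(1))n^2\norm g^2$, because $(Q_0+Q_1)_{ij}\ge1$ for $i\ne j$. In the second line, replace each displayed $Q_r$ by $\mathbf{11}'$. This costs $o(n^2)\norm g^2$ and leaves $2(\mathbf 1'G_0\mathbf 1)^2\ge0$. Since $\norm g\ge\norm{Mg}$, part ii) follows.\hfill\qedsymbol

\subsection{A reverse Poincar\'e inequality}

For a function $g$ with values in any Euclidean space, let
\[
x_0(g)=\E\norm g^2,\qquad x_k(g)=\E\sum_{e_1,\dots,e_k}\norm{\partial_{e_1}\cdots\partial_{e_k}g}^2 .
\]
Terms with a repeated dyad vanish.

\begin{lemma}[Interpolation]\label{lem:reverse}
For each $k\ge2$, there is a constant $C_k$ such that $x_1(g)\le C_k\{x_0(g)+x_k(g)\}$ for all $n$ and all $g$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:reverse}.} We use a discrete form of the standard variance bound for a Gaussian divergence. Let $\mu_e$ be the probability \eqref{eq:conditional}, $u_e=A_e-\mu_e$, and $w_e=\mu_e(1-\mu_e)\ge c$. Then $\E[u_eh]=\E[w_e\partial_eh]$ for every $h$, and $|\partial_f\mu_e|\le Cb_{ef}$. For scalar $g$, put $\chi=\sum_eu_e\partial_eg$. Then
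\[
\E[g\chi]=\E\sum_ew_e(\partial_eg)^2\ge cx_1,\qquad \E\chi^2=\E\sum_ew_e\,\partial_eg\,\partial_e\chi .
\]
By the product rule,
\[
\partial_e\chi=\partial_eg+\sum_{f\ne e}\Big\{u_f\,\partial_e\partial_fg+O\big(b_{ef}(|\partial_fg|+|\partial_e\partial_fg|)\big)\Big\}.
\]
The terms with $u_f$ contribute $\sum_{e\ne f}\E[w_f\,\partial_f(w_e\partial_eg)\,\partial_e\partial_fg]$ to $\E\chi^2$, and $|\partial_f(w_e\partial_eg)|\le C(|\partial_e\partial_fg|+b_{ef}|\partial_eg|)$. Since $b$ has bounded row sums, the Cauchy--Schwarz inequality gives $\E\chi^2\le C(x_1+x_2)$.

Thus $x_1^2\le Cx_0(x_1+x_2)$. For every $\eta>0$, this implies $x_1\le C_\eta x_0+\eta x_2$. The last inequality extends to vector-valued $g$ by summation, and it proves the case $k=2$. If the claim holds for $k$, apply it to $\partial g$ to get $x_2\le C_k(x_1+x_{k+1})$. Choosing $\eta=1/(2C_k)$ gives the claim for $k+1$.\hfill\qedsymbol

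\subsection{Central limit theorem given the degrees}\label{app:given}

Assumption \ref{ass:weak} is in force in this subsection. We call a scalar sequence $F$ \emph{regular} if $\sqrt n\,F$ is dense and $\E\norm{\partial F}^2$ is bounded. A regular $F$ has bounded variance. We apply Lemma \ref{lem:local} to $\sqrt n\,F$ with $R=n^{-1/2}$ and write $a^F$ for the resulting vector, so that $\E\norm{a^F}^2\le C$. By Lemma \ref{lem:dense} and Lemma \ref{lem:local} ii), $\G F$ is regular whenever $F$ is.

\begin{lemma}[Approximate spectral bounds]\label{lem:poincare}
There is a constant $C_0$, not depending on $F$, such that every regular $F$ satisfies
\begin{enumerate}[i)]
\item $\E\norm{M\partial F}^2\le C_0\Dir(F)+o(1)$,
\item $\Dir(F)\le C_0\Var F+o(1)$,
\item $\E\Var(F\mid d)\le C_0\Dir(F)+o(1)$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:poincare}.} In this proof, only the $O(\cdot)$ and $o(\cdot)$ terms depend on $F$. We have $\nabla_tF=(\partial F)\{t\}+O(n^{-3/2})$. Part i) follows from Lemma \ref{lem:abundant} ii), since $\norm{\partial F}^2=O(n)$ on $\Omega^c$.

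Four distinct dyads cover at least four nodes, so \eqref{eq:dense} gives
\[
x_4(F)=O\Big(n^{-1}\sum_{v=4}^8n^vn^{4-2v}\Big)=O(1/n).
\]
By \eqref{eq:count}, $\Dir(F)\le Cx_1(F)+o(1)$. Lemma \ref{lem:reverse} with $k=4$, applied to $F-\E F$, gives ii).

For iii), we subtract from $F$ a quadratic function of the degrees. Let $B=(\partial_e\partial_fF)_{e,f}$, a symmetric matrix with spectral norm $O(n^{-1/2})$. Lemma \ref{lem:reverse} with $k=3$, applied to $M\partial F$, and part i) give
\begin{equation}\label{eq:hessone}
\E\norm{MB}^2\le C\Dir(F)+o(1).
\end{equation}
Next fix a dyad $h$. Entry $(i,j)$ of $D'(\partial_hB)D$ is a sum over dyads $e\ni i$ and $f\ni j$. By \eqref{eq:dense}, it is $O(n^{-1/2-o})$, where $o$ is the number of distinct nodes among $i,j$ that are not in $h$. So $\norm{D'(\partial_hB)D}^2=O(1/n)$, and $\norm{P(\partial_hB)P}^2=O(n^{-3})$. With $\bar B=P(\E B)P$, Assumption \ref{ass:weak} yields
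\begin{equation}\label{eq:hesstwo}
\E\norm{PBP-\bar B}^2=O(1/n).
\end{equation}

Let $\zeta=P\partial F-\bar BA$. Its differences $\partial_f\zeta$ are the columns of $PB-\bar B=PBM+(PBP-\bar B)$. By Assumption \ref{ass:weak}, \eqref{eq:hessone}, and \eqref{eq:hesstwo},
\[
\E\norm{\zeta-\E\zeta}^2\le C\Dir(F)+o(1).
\]
The function $\phi=\frac12A'\bar BA+(\E\zeta)'A$ depends on $A$ only through $PA$, hence only through $d$. Moreover,
\[
\partial_e(F-\phi)=(M\partial F)_e+(\zeta-\E\zeta)_e-\bar B_{ee}\big(\tfrac12-A_e\big).
\]
Since $P_{ee}\le C/n$, we have $\bar B_{ee}=O(n^{-3/2})$. Assumption \ref{ass:weak} and part i) now give $\E\Var(F\mid d)\le\Var(F-\phi)\le C\Dir(F)+o(1)$.\hfill\qedsymbol

\begin{lemma}[Conditional central limit theorem]\label{lem:clt}
Let $F$ and $G$ be regular, and let $F^\circ=F-\E[F\mid d]$. Then
\begin{enumerate}[i)]
\item $\Var\Gamma(F,G)=O(1/n)$;
\item for every real $x$, $\E[e^{\mathrm ixF^\circ}\mid d]-\exp\{-x^2\E(F^\circ)^2/2\}\to0$ in $L^1$.
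\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:clt}.} Part i) follows from Lemma \ref{lem:local} iii) and Assumption \ref{ass:weak}.

We first prove ii) for $U=-\G G$, which is regular and has $\E[U\mid d]=0$. Let $\sigma^2=\E U^2=\E\,\Gamma(G,U)$. By \eqref{eq:parts}, Taylor's formula, and $|\nabla_tG|=O(n^{-1/2})$,
\[
\E[Ue^{\mathrm ixU}\mid d]=\mathrm ix\,\E[\Gamma(G,U)e^{\mathrm ixU}\mid d]+O\big(x^2n^{-1/2}\,\E[\norm{a^U}^2\mid d]\big).
\]
By i), $m(x)=\E[e^{\mathrm ixU}\mid d]$ satisfies $\dot m(x)=-x\sigma^2m(x)$ up to an error that tends to zero in $L^1$, uniformly for bounded $x$. Integrating gives $m(x)-e^{-x^2\sigma^2/2}\to0$ in $L^1$.

It remains to approximate $F^\circ$ by such a $U$. Let $F_0=F$ and $F_{j+1}=F_j+\G F_j/C_0$. Each $F_j$ is regular. By \eqref{eq:parts}, the Cauchy--Schwarz inequality, and Lemma \ref{lem:poincare} ii),
\[
\E(\G F_j)^2\le\big\{\Dir(F_j)\,\Dir(\G F_j)\big\}^{1/2}\le\big\{C_0\,\Dir(F_j)\,\E(\G F_j)^2\big\}^{1/2}+o(1).
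\]
So $\E(\G F_j)^2\le C_0\Dir(F_j)+o(1)$. Consequently,
\[
\Var F_{j+1}=\Var F_j-\frac{2\Dir(F_j)}{C_0}+\frac{\E(\G F_j)^2}{C_0^2}\le\Var F_j-\frac{\Dir(F_j)}{C_0}+o(1).
\]
Fix an integer $K$. Summing over $j<K$ shows that $\Dir(F_j)\le C/K+o(1)$ for some $j<K$. This index may depend on $n$, which does not affect regularity because $K$ is fixed. Put $U=F-F_j=-\G(\sum_{i<j}F_i/C_0)$. Then $F^\circ-U=F_j-\E[F_j\mid d]$, and Lemma \ref{lem:poincare} iii) gives $\E(F^\circ-U)^2\le C/K+o(1)$. Letting $n\to\infty$ and then $K\to\infty$ proves ii).\hfill\qedsymbol

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Baddeley, A. J. 2000. Time-invariance estimating equations. \emph{Bernoulli} 6.

Bhamidi, S., G. Bresler, and A. Sly. 2011. Mixing time of exponential random graphs. \emph{Annals of Applied Probability} 21.

Charbonneau, K. B. 2017. Multiple fixed effects in binary response panel data models. \emph{Econometrics Journal} 20.

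Chatterjee, S. 2009. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probability Theory and Related Fields} 143.

Chatterjee, S., and P. Diaconis. 2013. Estimating and understanding exponential random graph models. \emph{Annals of Statistics} 41.

Chatterjee, S., P. Diaconis, and A. Sly. 2011. Random graphs with a given degree sequence. \emph{Annals of Applied Probability} 21.

Comets, F., and M. Jan\v{z}ura. 1998. A central limit theorem for conditionally centred random fields with an application to Markov fields. \emph{Journal of Applied Probability} 35.

Deb, N. 2025. Pivotal CLTs for pseudolikelihood via conditional centering in dependent random fields. arXiv preprint.

Dzemski, A. 2019. An empirical model of dyadic link formation in a network with unobserved heterogeneity. \emph{Review of Economics and Statistics} 101.

Fang, X., S.-H. Liu, Q.-M. Shao, and Y.-K. Zhao. 2024. Normal approximation for exponential random graphs. arXiv preprint.

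Frank, O., and D. Strauss. 1986. Markov graphs. \emph{Journal of the American Statistical Association} 81.

Godambe, V. P. 1976. Conditional likelihood and unconditional optimum estimating equations. \emph{Biometrika} 63.

Graham, B. S. 2017. An econometric model of network formation with degree heterogeneity. \emph{Econometrica} 85.

Holland, P. W., and S. Leinhardt. 1981. An exponential family of probability distributions for directed graphs. \emph{Journal of the American Statistical Association} 76.

Jochmans, K. 2018. Semiparametric analysis of network formation. \emph{Journal of Business \& Economic Statistics} 36.

Mele, A. 2017. A structural model of dense network formation. \emph{Econometrica} 85.

Mukherjee, S., A. Sen, and Q. Wu. 2026. Joint parameters estimation in cubic tensor model. arXiv:2607.29619.

Mukherjee, S., and Y. Xu. 2023. Statistics of the two star ERGM. \emph{Bernoulli} 29.

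Neyman, J., and E. L. Scott. 1948. Consistent estimates based on partially consistent observations. \emph{Econometrica} 16.

Nickell, S. 1981. Biases in dynamic models with fixed effects. \emph{Econometrica} 49.

Pelican, A., and B. S. Graham. 2020. An optimal test for strategic interaction in social and economic network formation between heterogeneous agents. NBER working paper.

Sah, A., and M. Sawhney. 2023. Subgraph distributions in dense random regular graphs. \emph{Compositio Mathematica} 159.

Snijders, T. A. B., and M. A. J. van Duijn. 2002. Conditional maximum likelihood estimation under various specifications of exponential random graph models. In \emph{Contributions to Social Network Analysis, Information Theory, and Other Topics in Statistics}. University of Stockholm.

Stein, C. 1986. \emph{Approximate Computation of Expectations}. Institute of Mathematical Statistics.

Stewart, J. R., and M. Schweinberger. 2020. Pseudo-likelihood-based $M$-estimation of random graphs with dependent edges and parameter vectors of increasing dimension. arXiv preprint.

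Strauss, D., and M. Ikeda. 1990. Pseudolikelihood estimation for social networks. \emph{Journal of the American Statistical Association} 85.

Wu, L. 2006. Poincar\'e and transportation inequalities for Gibbs measures under the Dobrushin uniqueness condition. \emph{Annals of Probability} 34.
\par}

\end{document}
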